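# The contact sphere theorem in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the contact sphere theorem of Etnyre, Komendarczyk and Massot from dimension three to all higher dimensions, with constants independent of the dimension. A contact manifold with a complete compatible 8/9-pinched metric is a linear quotient of the standard contact sphere. Under 9/16-pinching, its universal cover minus a point is standard contact Euclidean space. We also show that strictly convex geodesic balls embed in the standard contact space.

## 1. Introduction

Let $(M,\xi)$ be a connected cooriented contact manifold of dimension $N=2n+1$. As in [EKM1, EKM2], a metric $g=\langle\,,\rangle$ is *compatible* with $\xi$ if there is a contact form $\alpha$ whose Reeb field $T$ is the unit normal to $\xi$, and
$$d\alpha(X,Y)=2c\,\langle\phi X,Y\rangle .$$
Here $c>0$ is an arbitrary constant, and $\phi$ is an orthogonal complex structure on $\xi$, extended by $\phi T=0$. Every contact structure has compatible metrics. A metric is *$\delta$-pinched* if, after scaling, its sectional curvature satisfies $\delta\le K\le1$. The contact sphere problem asks whether pinching of a compatible metric forces $\xi$ to be standard.

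### Previous results

In dimension three, Etnyre, Komendarczyk and Massot [EKM1] proved that $4/9<K\le1$ makes the universal cover the standard contact $S^3$. Ge and Huang [GH] improved $4/9$ to $1/4$. Both proofs establish tightness and then use Eliashberg's uniqueness theorem for tight structures on $S^3$. This route fails for $N\ge5$, where spheres and Euclidean spaces carry exotic tight structures [Us, FH].

The higher-dimensional theory was begun in [EKM2], which obtains two results on geodesic balls.

* If $K\le\kappa$, balls of radius less than $\min(\operatorname{inj},\pi/(2\sqrt\kappa))$ are tight [EKM2, Theorem 1.1].
* If $|K|\le\kappa$, balls of radius less than
$$\min\Big(\frac{\operatorname{inj}}2,\ \frac1{208\,n^2\max(\sqrt\kappa,\|[\phi,\phi]\|,2c)}\Big)$$
embed in the standard contact $\mathbb R^{2n+1}$ [EKM2, Theorem 1.5]. Here $[\phi,\phi]$ is the Nijenhuis torsion on $\xi$.

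Global results are known under rigid hypotheses. For $N\ge5$, a compatible metric of constant curvature is Sasakian [Ol]. Closed simply connected Sasakian manifolds with positive transverse bisectional curvature are weighted spheres [HS]. The Brendle–Schoen theorem [BS] identifies the smooth manifold under strict $1/4$-pinching, but says nothing about $\xi$. To my knowledge, no pinching theorem for general compatible metrics was known in any dimension $N\ge5$.

### New results

**Theorem A.** *Let $N\ge5$, and let $(M,\xi)$ have a complete compatible $8/9$-pinched metric. Then the universal cover $\widetilde M$ is contactomorphic to $(S^{2n+1},\xi_{\rm st})$. The contactomorphism conjugates the group of all $\alpha$-preserving isometries of $\widetilde M$ into $U(n+1)$. In particular,*
$$(M,\xi)\cong(S^{2n+1},\xi_{\rm st})/\Gamma$$
*for a finite subgroup $\Gamma\subset U(n+1)$ acting freely.*

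**Theorem B.** *Let $N\ge5$, and let $(M,\xi)$ have a complete compatible $9/16$-pinched metric. Then $\widetilde M$ minus a point is contactomorphic to $(\mathbb R^{2n+1},\xi_{\rm st})$. Hence $\xi$ is universally tight, and there is a homeomorphism $\widetilde M\to S^{2n+1}$ that is a contactomorphism away from one point.*

**Theorem C.** *Let $N\ge3$ and let $g$ be complete and compatible. Suppose $r\le\operatorname{inj}(p)$ and $d(p,\cdot)^2$ has positive definite Hessian on $B(p,r)$. Then every ball $B(p,r')$ with $r'<r$ has an embedding in $\mathbb R^{2n+1}$ that pulls the standard contact form back to $\alpha$. If $K\le\kappa$, this applies with $r=\min(\operatorname{inj}(p),\pi/(2\sqrt\kappa))$.*

No assumption is made on $c$, on the Nijenhuis torsion, or on the Reeb dynamics. Theorem C strengthens both curvature estimates of [EKM2] quoted above. Its radius is sharp for embeddings preserving the form, since larger balls in the round sphere contain closed Reeb orbits. I do not claim that $8/9$ and $9/16$ are optimal. Whether strict $1/4$-pinching suffices for $N\ge5$ is not decided here.

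### Method

The strategy resembles that of Curry, Pelayo and Tang [CPT]. They run Moser's path method with a solution of the $d$-equation that is controlled in the supremum norm, and they control the resulting flow through a radial function.

For Theorem A we solve a nonlinear $d$-equation, $F+d^Da+a\wedge a=0$, with a supremum bound independent of the dimension. That bound produces a linear path of contact forms from $\xi$ to the standard structure. Theorems B and C use radial control of flows on open manifolds.

The idea of flattening a connection on $TM\oplus\mathbb R$ is Ruh's [Ru]; see [GKR] for equivariant pinching. The step that requires $N\ge5$ is a dimension count, which bounds $c$ by the curvature.

## 2. Curvature controls the contact data

We use $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and put $R_1(X,Y)Z=\langle Y,Z\rangle X-\langle X,Z\rangle Y$. Tensors, including $\langle\,,\rangle$, are extended complex multilinearly. We write $|\cdot|$ for the Hermitian norm and $\|\cdot\|$ for the operator norm. The complex sectional curvature is
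$$K^{\mathbb C}(W,V)=\langle R(W,V)\bar V,\bar W\rangle/|W\wedge V|^2 .$$

The following estimates are classical (Berger; see [Ka, He]).

**Lemma 1.** *Suppose $|K-m|\le\eta$ at a point, and put $R_0=R-mR_1$. Then*
$$\|R_0(X,Y)\|\le\tfrac43\eta|X||Y|,\qquad |K^{\mathbb C}-m|\le\tfrac53\eta .$$

*Proof.* The operator $R_0(\cdot,U)U$ is symmetric, so its norm is at most $\eta|U|^2$. The Bianchi identity gives
$$6R_0(X,Y)Z=\sum_\pm\pm\big[R_0(X,Y\pm Z)(Y\pm Z)-R_0(Y,X\pm Z)(X\pm Z)\big].$$
For unit vectors the right side has norm at most $8\eta$. This proves the first bound.

By Takagi's factorization, a complex plane has a unitary basis $W=w_1+iw_2$, $V=w_3+iw_4$ with the real vectors $w_j$ mutually orthogonal. By the Bianchi identity,
$$\langle R_0(W,V)\bar V,\bar W\rangle=\sum_{j=1,2}\sum_{k=3,4}\langle R_0(w_j,w_k)w_k,w_j\rangle-2\langle R_0(w_1,w_2)w_4,w_3\rangle .$$
The double sum is at most $\eta$ in absolute value. The last term is at most $2\cdot\frac43\eta\cdot\frac14$. ∎

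Let $E=TM\oplus\mathbb Re$, where $e$ is a unit vector orthogonal to $TM$. Extend $\nabla$ by $\nabla e=0$, and define metric connections
$$D^s_X=\nabla_X+s\,\Theta_X,\qquad \Theta_XU=\langle U,e\rangle X-\langle U,X\rangle e .$$
The curvature of $D^s$ equals $R-s^2R_1$ on $TM$ and annihilates $e$. Define an orthogonal complex structure on $E$ by $Je=T$ and $J|_\xi=\phi$. Put
$$SX=(D^c_XJ)e=\nabla_XT-c\,\phi X\in\xi .$$

These objects come from the cone $\mathbb R_+\times M$ with
$$\hat g=c^{-2}dr^2+r^2g,\qquad \Omega=\tfrac1{2c}\,d(r^2\alpha).$$
The cone is almost Kähler. Along $r=1$ its tangent bundle is $E$, with $e=c\,\partial_r$. There $\Omega=\langle J\cdot,\cdot\rangle$, and the Levi-Civita connection $\hat\nabla$ restricts to $D^c$. Moreover $\hat\nabla_eJ=0$, and the curvature $\hat R$ vanishes whenever one argument is $e$.

**Proposition 2.** *If $N\ge5$ and $|K-m|\le\eta$ at a point, then at that point:*

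1. $m-\eta\le c^2\le m+\frac53\eta$;
2. $\|D^c_XJ\|^2\le\frac{20}3\eta\,|X|^2$;
3. $\|S\|^2\le c^2-(m-\eta)$.

*Proof.* On the cone, let $Z,W,V$ be fields of type $(1,0)$. Put $A(Z,W,V)=\langle\hat\nabla_ZW,V\rangle$. This is a tensor, skew in $W,V$. For any vector $U$,
$$(\hat\nabla_U\Omega)(W,V)=2i\langle\hat\nabla_UW,V\rangle,\qquad(\hat\nabla_U\Omega)(W,\bar V)=0 .$$
Thus $d\Omega(\bar Z,W,V)=0$ says that $\hat\nabla_{\bar Z}$ preserves type $(1,0)$. By conjugation, $\hat\nabla_Z$ preserves type $(0,1)$. For real vectors it follows that
$$\langle(\hat\nabla_{U_1}J)U_2,U_3\rangle=2\operatorname{Re}\big(2i\,A(U_1^{1,0},U_2^{1,0},U_3^{1,0})\big).\tag{1}$$

The equation $d\Omega(Z,W,V)=0$ says that the cyclic sum of $A$ vanishes. Hence $\langle[W,V],Z\rangle=-A(Z,W,V)$.

Choose a unitary $(1,0)$-basis $Z_0,\dots,Z_n$ with $Z_0=(e-iT)/\sqrt2$. Since $\hat\nabla_eJ=0$, we have $A(Z_0,\cdot,\cdot)=0$. The fields $\hat\nabla_W\hat\nabla_V\bar V$ and $\hat\nabla_V\hat\nabla_W\bar V$ have type $(0,1)$, so they pair to zero with $\bar W$. We obtain A. Gray's identity [Gr]:
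$$\langle\hat R(W,V)\bar V,\bar W\rangle=-\langle\hat\nabla_{[W,V]^{0,1}}\bar V,\bar W\rangle=-\sum_{k=1}^n|A(Z_k,W,V)|^2 .$$
Let $W',V'$ be the projections of $W,V$ to $TM\otimes\mathbb C$. This projection is injective on $(1,0)$-vectors. For independent $W,V$ the identity reads
$$\sum_{k=1}^n|A(Z_k,W,V)|^2=\big(c^2-K^{\mathbb C}(W',V')\big)\,|W'\wedge V'|^2 .\tag{2}$$

The equations $A(Z_k,W,V)=0$, for $1\le k\le n$, are $n$ linear equations in the Plücker coordinates of $W\wedge V$. The Grassmannian of 2-planes in $\mathbb C^{n+1}$ is a projective variety of dimension $2(n-1)$, which is at least $n$ because $n\ge2$. So the equations have a common solution. By (2), some complex sectional curvature equals $c^2$. Lemma 1 now gives $c^2\le m+\frac53\eta$.

By (2) and Lemma 1, it follows that $|A(Z,W,V)|^2\le\frac{10}3\eta$ for all unit $Z,W,V$. Since $|U^{1,0}|=|U|/\sqrt2$, formula (1) gives assertion 2.

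Finally, take $W=Z_0$ and $V=(Y-i\phi Y)/\sqrt2$, where $Y\in\xi$ is a unit vector. The right side of (2) becomes
$$\tfrac12\Big(c^2-\tfrac12\big(K(T,Y)+K(T,\phi Y)\big)\Big)\le\tfrac12(c^2-m+\eta).$$
Then (1) gives $\langle SX,Y\rangle^2\le(c^2-m+\eta)|X|^2$. This proves assertion 3 and the lower bound in assertion 1. ∎

**Remark (pointwise pinching).** Suppose $\delta\kappa(x)\le K\le\kappa(x)$ for a positive function $\kappa$. Assertion 1 gives $\delta\kappa\le c^2\le\frac{4-\delta}3\kappa$. Since $c$ is constant, the metric is globally $\frac{3\delta^2}{4-\delta}$-pinched. So Theorem A also holds under pointwise $20/21$-pinching, and Theorem B under pointwise $4/5$-pinching.

## 3. A flat connection with a supremum bound

For an endomorphism-valued form, $\|\cdot\|_\infty$ denotes the supremum of the operator norm over unit arguments.

**Proposition 3.** *Let $M$ be a closed simply connected Riemannian manifold with $N\ge5$ and $|K-1|\le\eta=1/17$. There is a continuous 1-form $a$ with values in the skew endomorphisms of $E$ such that:*

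* *$\|a\|_\infty<0.14$, and $a$ is invariant under all isometries;*
* *$D^1+a$ has a global parallel orthonormal frame of class $C^1$.*

*Proof.* Put $\sigma=(1-2\eta)^{-1}=17/15$ and $R_0=R-R_1$. Let $D$ be any smooth metric connection on $E$, with curvature $F$. We construct, without making choices, a smooth metric connection $D'=D+a_D$ whose curvature $F'$ satisfies
$$\|a_D\|_\infty\le\sigma\|F\|_\infty,\qquad \|F'\|_\infty\le\Big(\tfrac43\eta^2\sigma^2+\tfrac43\eta\sigma+\tfrac83\sigma^2\|F\|_\infty\Big)\|F\|_\infty .\tag{3}$$
We then iterate.

**Step 1: integration along geodesics.** Let $P$ be the space of pairs $(w,\rho)$, with $w$ a unit tangent vector and $\rho\in[0,\pi]$. Let $\gamma$ be the geodesic with $\dot\gamma(0)=w$. Put $\pi_0(w,\rho)=\gamma(0)$ and $\pi_1(w,\rho)=\gamma(\rho)$.

Identify the fibres of $E$ along $\gamma$ by $D$-parallel transport. Then $\pi_1^*D=\pi_0^*D+b$ for a smooth 1-form $b$ on $P$, and
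$$\pi_1^*F=\pi_0^*F+d^Db+b\wedge b.\tag{4}$$
The variation formula for parallel transport gives
$$b(\zeta)=\int_0^\rho F(\dot\gamma,V)\,ds,\tag{5}$$
where $V$ is the normal part of the Jacobi field determined by $\zeta\in TP$.

In a parallel frame of $TM$, we have $V''+V=-R_0(V,\dot\gamma)\dot\gamma$. Let $V_0$ solve $V_0''+V_0=0$ with the same initial data. For $s\le\pi$,
$$|V(s)-V_0(s)|\le\eta\int_0^s\sin(s-s')\,|V(s')|\,ds' .$$
Integration gives $\int_0^\rho|V-V_0|\le2\eta\int_0^\rho|V|$. Therefore
$$\int_0^\rho|V|\le\sigma\int_0^\rho|V_0|,\qquad|V(\rho)-V_0(\rho)|\le\eta\sigma\int_0^\rho|V_0| .\tag{6}$$

**Step 2: lifting vectors to $P$.** The map $(w,\rho)\mapsto\cos\rho\,e+\sin\rho\,w$ identifies the interior of $P$ with the unit sphere bundle of $E$ minus $\pm e$. Let $\tilde X$ be the horizontal lift of $X$ for the fixed connection $D^1$. Along $\tilde X$,
$$\dot\rho=-\langle X,w\rangle,\qquad\nabla w=-\cot\rho\;X^\perp,\qquad\text{where }X^\perp=X-\langle X,w\rangle w .$$
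So for $\zeta=\tilde X$,
$$V_0(s)=\frac{\sin(\rho-s)}{\sin\rho}X^\perp,\qquad\int_0^\rho|V_0|=\tau_X:=\tan(\rho/2)\,|X^\perp| .$$
At the endpoint, $\dot\rho$ cancels the tangential part of the Jacobi field, so $d\pi_1(\tilde X)=V(\rho)$. Since $V_0(\rho)=0$, (5) and (6) give
$$\|b(\tilde X)\|\le\sigma\|F\|_\infty\tau_X,\qquad|d\pi_1(\tilde X)|\le\eta\sigma\,\tau_X .\tag{7}$$

If $X$ and $Y$ commute, then $[\tilde X,\tilde Y]$ is the vertical vector given by the curvature of $D^1$. It has $\dot\rho=0$ and $\dot w=-R_0(X,Y)w$, so $V_0(s)=\sin s\;\dot w$. Lemma 1 gives
$$\|b([\tilde X,\tilde Y])\|\le\tfrac43\eta\sigma\|F\|_\infty(1-\cos\rho)\,|X||Y| .\tag{8}$$

**Step 3: averaging.** Let $\operatorname{av}$ denote the average over the unit sphere of $E_x$. For this measure $w$ is uniform, and $\rho$ is independent of $w$ with density proportional to $\sin^{N-1}\rho$. Put $I_k=\int_0^\pi\sin^k$. Then $\operatorname{av}\cos\rho=0$, and for unit $X$,
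$$\operatorname{av}\tau_X=\frac{I_{N-2}}{I_{N-1}}\cdot\frac{I_{N-1}}{I_{N-2}}=1,\qquad\operatorname{av}\tau_X^2=\frac N{N-2}\cdot\frac{N-1}N\le\frac43 .\tag{9}$$
In each product, the first factor comes from $\rho$ and the second from $w$.

Define $a_D(X)=\operatorname{av}b(\tilde X)$. This form is smooth, because $\sin\rho\cdot\tilde X$ is smooth on all of $P$. The first bound in (3) follows from (7) and (9).

Parallel transport by $D^1$ preserves the fibre measure. Hence
$$D_X(\operatorname{av}h)=\operatorname{av}\big((\pi_0^*D)_{\tilde X}h\big)$$
for smooth sections $h$ of $\pi_0^*\operatorname{End}E$ that vanish near $\rho=0,\pi$. The identity also holds for $h=b(\tilde Y)$. Indeed, $h=O(1/\sin\rho)$ and its derivative along $\tilde X$ is $O(1/\sin^2\rho)$. So cutting off within distance $\varepsilon$ of $\rho=0,\pi$ causes errors that are uniformly $O(\varepsilon^{N-2})$.

For commuting $X,Y$ we have $F'(X,Y)=F(X,Y)+d^Da_D(X,Y)+[a_D(X),a_D(Y)]$. Evaluating (4) on $\tilde X,\tilde Y$ and averaging therefore gives
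$$F'(X,Y)=\operatorname{av}(\pi_1^*F)(\tilde X,\tilde Y)+\operatorname{av}b([\tilde X,\tilde Y])-\operatorname{av}\big[b(\tilde X)-a_D(X),\,b(\tilde Y)-a_D(Y)\big].$$

Take $X,Y$ of unit length at the point considered. By (7), (8) and (9), the first two terms have norms at most $\frac43\eta^2\sigma^2\|F\|_\infty$ and $\frac43\eta\sigma\|F\|_\infty$. For a unit vector $U\in E_x$,
$$\operatorname{av}\big|(b(\tilde X)-a_D(X))U\big|^2\le\operatorname{av}|b(\tilde X)U|^2\le\tfrac43\sigma^2\|F\|_\infty^2 .$$
By skewness and Cauchy–Schwarz, the average of each of the two products in the commutator has norm at most $\frac43\sigma^2\|F\|_\infty^2$. This proves (3).

**Step 4: iteration.** Put $D_0=D^1$ and $D_{j+1}=D_j'$, with curvatures $F_j$. Lemma 1 gives $\|F_0\|_\infty\le4/51$. Whenever $\|F\|_\infty\le4/51$, the bracket in (3) is at most
$$\theta=\frac{12+180+544}{2025}=\frac{736}{2025}<1 .$$
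So $\|F_j\|_\infty\le\frac4{51}\theta^j$, and $D_j$ converges uniformly to a connection $D^1+a$ with
$$\|a\|_\infty\le\frac{17}{15}\cdot\frac4{51}\cdot\frac1{1-\theta}=\frac{180}{1289}<0.14 .$$
Every step commutes with isometries, so $a$ is invariant.

A piecewise smooth loop bounds a disc. Its $D_j$-holonomy differs from the identity by at most $\|F_j\|_\infty$ times the area of the disc. Parallel transport is continuous under uniform convergence of connections. Hence transport for $D^1+a$ is independent of the path, and it defines a global orthonormal frame. The members $U$ of this frame are continuous and satisfy $D^1U=-aU$ along every smooth curve, so they are $C^1$. ∎

## 4. Proof of Theorem A

Replace $M$ by its universal cover, which is closed by Myers' theorem. Scale so that $|K-1|\le1/17$; scaling preserves compatibility. Let $G$ be the compact Lie group of isometries preserving $\alpha$.

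Let $\mathbb V$ be the Euclidean space of parallel sections of $D^1+a$. It has dimension $2n+2$, and $G$ acts on it orthogonally. Identify every fibre $E_x$ with $\mathbb V$. Then $e$ and $J$ become $G$-equivariant $C^1$ maps
$$\Phi:M\to S^{2n+1}\subset\mathbb V,\qquad x\mapsto J_x\in\operatorname{End}\mathbb V .$$

**Step 1: $J_x$ varies slowly.** We have
$$dJ(X)=D^c_XJ+(1-c)[\Theta_X,J]+[a(X),J].$$
The operator $\Theta_T$ commutes with $J$. For $X\in\xi$, the operators $\Theta_X$ and $J\Theta_XJ^{-1}$ act in orthogonal planes. Hence $\|[\Theta_X,J]\|\le|X|$ for all $X$.

Proposition 2 gives $16/17\le c^2\le56/51$, so $|c-1|<0.05$. It also gives $\|D^cJ\|_\infty\le\sqrt{20/51}<0.63$. Therefore
$$\|dJ\|_\infty<0.63+0.05+0.28=0.96<k:=\sqrt{16/17}.\tag{10}$$

**Step 2: a constant complex structure.** Let $J_*$ be the average of $J_y$ over $y\in M$. It is skew and commutes with $G$.

Since $K\ge k^2$, the diameter of $M$ is at most $\pi/k$. For a unit vector $U\in\mathbb V$, (10) shows that the angle between $J_xU$ and $J_yU$ is less than $k\,d(x,y)$ when $y\ne x$. Hence
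$$\langle J_xU,J_*U\rangle>\frac1{\operatorname{vol}M}\int_M\cos\big(k\,d(x,y)\big)\,dy=-1+\int_0^{\pi/k}k\sin(kr)\,\frac{\operatorname{vol}B(x,r)}{\operatorname{vol}M}\,dr\ \ge\ 0 .\tag{11}$$
For the last inequality, Bishop–Gromov bounds the volume ratio below by its value on the sphere of curvature $k^2$, where the expression is zero.

So $J_*$ is invertible. Write $J_*=J_0Q$ with $Q=(-J_*^2)^{1/2}$. Then $J_0$ is an orthogonal complex structure commuting with $G$. We claim that
$$\langle J_xU,J_0U\rangle>0\qquad\text{for all }x\text{ and all }U\ne0 .\tag{12}$$
Put $O=J_x^{-1}J_0$, an orthogonal operator. By (11), $OQ$ has positive definite symmetric part. If $OW=\zeta W$ with $0\ne W\in\mathbb V\otimes\mathbb C$, then
$$0<\operatorname{Re}\langle OQW,\bar W\rangle=(\operatorname{Re}\zeta)\,\langle QW,\bar W\rangle .$$
Thus every eigenvalue of $O$ has positive real part. Since $O$ is normal, (12) follows.

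**Step 3: a diffeomorphism.** For a map $\Psi:M\to S^{2n+1}$, consider the map $(r,x)\mapsto r\Psi(x)$ on the cone. Its differential at $(1,x)$ is the endomorphism of $E_x=\mathbb V$ given by
$$\Lambda(X+se)=d\Psi(X)+cs\,\Psi(x).$$
For $\Psi=\Phi$ we have $d\Phi(X)=X+a(X)e$, and so
$$(\Lambda-1)(X+se)=a(X)e+(c-1)se .$$
The two terms on the right are orthogonal, so $\|\Lambda-1\|<0.14$.

Approximate $\Phi$ in $C^1$ by a smooth map to $\mathbb V$, average over $G$, and normalize. This gives a smooth equivariant map $\Psi:M\to S^{2n+1}$ with $\|\Lambda-1\|\le0.2$ everywhere. It is a local diffeomorphism from a closed connected manifold to the sphere, hence a diffeomorphism.

**Step 4: the path.** Let $\alpha_{\rm st}=\langle J_0v,dv\rangle$ be the standard contact form on the unit sphere of $(\mathbb V,J_0)$. Consider the $G$-invariant forms
$$\alpha_t=\frac{1-t}c\,\alpha+t\,\Psi^*\alpha_{\rm st},\qquad0\le t\le1 .$$
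The form $\alpha_t$ is contact if and only if $\Omega_t=\frac12d(r^2\alpha_t)$ is nondegenerate along $r=1$. There,
$$\Omega_t(U,U')=(1-t)\langle J_xU,U'\rangle+t\,\langle J_0\Lambda U,\Lambda U'\rangle .$$
Given a unit vector $U$, let $U'$ be the unit vector in the direction of $J_xU+J_0U$. By (12),
$$\langle J_xU,U'\rangle=\langle J_0U,U'\rangle>1/\sqrt2 .$$
It follows that
$$\langle J_0\Lambda U,\Lambda U'\rangle>1/\sqrt2-2(0.2)-(0.2)^2>0 .$$
So $\Omega_t(U,U')>0$, and every $\alpha_t$ is contact.

Let $X_t\in\ker\alpha_t$ be the unique vector field for which $\iota_{X_t}d\alpha_t+\dot\alpha_t$ vanishes on $\ker\alpha_t$. It is $G$-invariant. By the Moser–Gray argument [Ge, Theorem 2.2.2], its flow $\psi_t$ carries $\xi$ to $\ker\alpha_t$. Thus $\Psi\circ\psi_1$ is a contactomorphism onto the standard sphere. It is equivariant for the unitary action of $G$ on $(\mathbb V,J_0)$. The deck group is a subgroup of $G$, which gives the last assertion. ∎

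## 5. Proof of Theorem B

Assume that $M$ is closed and simply connected, with $9/16\le K\le1$. We use two facts from the classical sphere theorem [dC, Chapter 13].

* (Klingenberg) The injectivity radius is at least $\pi$.
* (Berger) If $d(p,q)=\operatorname{diam}M$ and $2\pi/3<r<\pi$, then $M=B(p,r)\cup B(q,r)$.

**Lemma 4.** *There is $r\in(2\pi/3,\pi)$ with the following property. For every $p$ there is a contact flow $\psi_p^t$ on $M$, supported in $B(p,\pi)$ and fixing $p$, which contracts $\overline B(p,r)$ uniformly to $p$ as $t\to\infty$.*

*Proof.* Apply Proposition 2 with $m=25/32$ and $\eta=7/32$. It gives $c^2\le55/48$ and $\|S\|^2\le c^2-9/16$. The function $c-\sqrt{c^2-9/16}$ is decreasing in $c$, so
$$c-\|S\|\ge\frac{\sqrt{55}-\sqrt{28}}{\sqrt{48}}>\frac1{2\sqrt3}.\tag{13}$$

Let $\rho=d(p,\cdot)$. For $0<\rho<\pi$, Hessian comparison places the eigenvalues of $\operatorname{Hess}\rho$ on $(\nabla\rho)^\perp$ in the interval $[\cot\rho,\frac34\cot\frac{3\rho}4]$. The length $\ell(\rho)$ of this interval is increasing in $\rho$, and $\ell(2\pi/3)=1/\sqrt3$. By (13) we can choose $r\in(2\pi/3,\pi)$ and $\varepsilon\in(0,1)$ such that
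$$c-\|S\|-\tfrac12\ell(\rho)\ge2c\,\varepsilon\qquad\text{for }0<\rho\le r .$$

Put $f=\rho^2/2$ and $u=\langle\nabla\rho,T\rangle$. The function $H=df(T)=\rho u$ is smooth on $B(p,\pi)$. Its contact vector field is
$$X_H=HT+\tfrac1{2c}\,\phi\nabla H .$$
Let $Y=\phi\nabla\rho$. It is orthogonal to both $\nabla\rho$ and $T$, and $|Y|^2=1-u^2$. Using $\nabla_YT=c\,\phi Y+SY$, we get
$$d\rho(X_H)=\rho u^2-\frac{dH(Y)}{2c}=\rho u^2+\frac\rho{2c}\Big(c|Y|^2-\langle SY,\nabla\rho\rangle-\operatorname{Hess}\rho\,(Y,T)\Big).$$

The $\xi$-component of $\nabla\rho$ has length $|Y|$, so $|\langle SY,\nabla\rho\rangle|\le\|S\||Y|^2$. In the Hessian term we may replace $T$ by $T-u\nabla\rho$. This vector has length $|Y|$ and is orthogonal to $Y$ and $\nabla\rho$. Hence $|\operatorname{Hess}\rho\,(Y,T)|\le\frac12\ell(\rho)|Y|^2$.

We conclude that $d\rho(X_H)\ge\varepsilon\rho$, that is, $df(X_H)\ge2\varepsilon f$ on $\overline B(p,r)$. Cut off $H$ between $\overline B(p,r)$ and the boundary of $B(p,\pi)$, and let $\psi_p^t$ be the flow of $-X_H$. Then $f\circ\psi_p^t\le e^{-2\varepsilon t}f$ on $\overline B(p,r)$ for all $t\ge0$. ∎

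The rest is an engulfing argument; compare [CKS] and the two-ball strategy discussed in [EKM1, §6]. A *Darboux ball* is the image of the closed unit ball of $(\mathbb R^{2n+1},\xi_{\rm st})$ under a coorientation-preserving contact embedding. We use the contact disc theorem [Ge, Theorem 2.6.7]: any two such embeddings into a connected contact manifold differ by a compactly supported contact isotopy.

Choose $p,q$ with $d(p,q)=\operatorname{diam}M\ge\pi$. Apply $\psi_p^{-t}$, with $t$ large, to a small Darboux ball around $p$. This gives a Darboux ball $\Delta$ with
$$\overline B(p,r)\subset\operatorname{int}\Delta,\qquad q\notin\Delta .$$

Let $C\subset M\setminus\{q\}$ be compact. For large $t$, the set $\psi_q^t(B(q,r))$ misses $C$. By Berger's covering, $C$ then lies in the interior of the Darboux ball $\psi_q^t(\Delta)$, which does not contain $q$. So $M\setminus\{q\}$ is the union of Darboux balls $\Delta_i$ with $\Delta_i\subset\operatorname{int}\Delta_{i+1}$.

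We construct contact embeddings $j_i:\Delta_i\to\mathbb R^{2n+1}$ inductively, starting from the chart of $\Delta_1$. Given $j_i$, compose the chart of $\Delta_{i+1}$ with a dilation $(x,y,z)\mapsto(sx,sy,s^2z)$. For large $s$ this gives an embedding $j'$ such that $j'(\operatorname{int}\Delta_{i+1})$ contains both $j_i(\Delta_i)$ and the Euclidean ball of radius $i$.

By the disc theorem, there is a compactly supported contactomorphism $\chi$ of $j'(\operatorname{int}\Delta_{i+1})$ with $\chi\circ j'=j_i$ on $\Delta_i$. Put $j_{i+1}=\chi\circ j'$. The union of the $j_i$ is a contactomorphism from $M\setminus\{q\}$ onto $\mathbb R^{2n+1}$.

The standard sphere minus a point is also the standard $\mathbb R^{2n+1}$, so one-point compactification gives the stated homeomorphism. An overtwisted disc could be moved off $q$ by a contact isotopy, but the standard $\mathbb R^{2n+1}$ contains none [BEM]. ∎

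## 6. Proof of Theorem C

We pass to the space of Reeb orbits and apply the path method there. The use of a plurisubharmonic function to control Moser's flow follows [Mc, EG]. The link between Riemannian convexity and pseudoconvexity appears in [EKM2] and, for almost Kähler manifolds, in [CG].

**Step 1: a global transversal.** Put $\rho=d(p,\cdot)$ and $f=\rho^2/2$. Reeb orbits are geodesics, since $\langle\nabla_TT,X\rangle=d\alpha(T,X)=0$. Thus $T(Tf)=\operatorname{Hess}f(T,T)$ has a positive lower bound on each compact subset of $B(p,r)$.

Following an orbit in the direction in which $f$ decreases, we therefore reach
$$\Sigma=\{Tf=0\}\cap B(p,r)$$
in finite time. So each maximal Reeb segment in $B(p,r)$ meets $\Sigma$ exactly once, transversally. The Reeb flow identifies $B(p,r)$ with an open subset of $\Sigma\times\mathbb R$, on which $\alpha=dz+\lambda$ with $\lambda=\alpha|_\Sigma$.

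The ball $B(p,r')$ lies over $\Sigma'=\Sigma\cap\{\rho\le r'\}$. The only critical point of $f|_\Sigma$ is the nondegenerate minimum $p$, so $\Sigma'$ is a closed ball.

It suffices to find a symplectic embedding $j:(\Sigma',d\lambda)\to(\mathbb R^{2n},d\lambda_{\rm st})$. Indeed, then $\lambda-j^*\lambda_{\rm st}=d\beta$ for a function $\beta$, and $(x,z)\mapsto(j(x),z+\beta(x))$ pulls $dz+\lambda_{\rm st}$ back to $\alpha$.

**Step 2: a plurisubharmonic function.** Transfer $\phi$ to an almost complex structure $I$ on $\Sigma$ by projecting along $T$. It is tamed by $d\lambda$. Write $d^Ih=-dh\circ I$, and similarly $d^J$ on the cone.

Pull $f$ back to the cone. By (1), $(\hat\nabla_UJ)JU=(\hat\nabla_{JU}J)U$. Hence
$$dd^Jf(U,JU)=\widehat{\operatorname{Hess}}f(U,U)+\widehat{\operatorname{Hess}}f(JU,JU).$$
Along $r=1$ the cone Hessian is
$$\widehat{\operatorname{Hess}}f(X+se,X+se)=\operatorname{Hess}f(X,X)-2cs\,df(X).$$

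Since $Tf=0$ on $\Sigma$, the restriction of $d^Jf$ to $\mathbb R_+\times\Sigma$ is the pullback of $d^I(f|_\Sigma)$. For $0\ne v\in T\Sigma$, write $Iv=\phi v+sT$ and put $U=v+se$. Then $JU=Iv-\alpha(v)e$. So if $df(v)=df(Iv)=0$,
$$dd^If(v,Iv)=\operatorname{Hess}f(v,v)+\operatorname{Hess}f(Iv,Iv)>0 .$$
For $h=\exp(\mu f)$ we have
$$dd^Ih(v,Iv)=\mu h\,\big(dd^If(v,Iv)+\mu\,df(v)^2+\mu\,df(Iv)^2\big).$$
By compactness, $dd^Ih$ tames $I$ on $\Sigma'$ when $\mu$ is large.

**Step 3: the path.** The forms $\omega_t=d\lambda+t\,dd^Ih$, for $t\ge0$, all tame $I$. Moser's vector field is defined by $\iota_{X_t}\omega_t=-d^Ih$. It satisfies
$$dh(X_t)=-\omega_t(X_t,IX_t),$$
which is negative away from $p$. So its flow never leaves $\Sigma'$, and it embeds $(\Sigma',d\lambda)$ in $(\Sigma',\omega_t)$ for every $t\ge0$.

Choose a primitive $\lambda'$ of $d\lambda$ that vanishes at $p$. Let $Z_t$ be the Liouville field of $d^Ih+\lambda'/t$. These fields vanish at $p$ and converge in $C^1$, as $t\to\infty$, to the Liouville field $Z$ of $d^Ih$. For some $\varepsilon>0$,
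$$dh(Z)=dd^Ih(Z,IZ)\ge\varepsilon\rho^2 .$$
Since $|dh|=O(\rho)$ and $|Z_t-Z|=o(1)\,\rho$, we get $dh(Z_t)\ge\varepsilon\rho^2/2$ for large $t$.

The backward flow of $Z_t$ therefore carries $\Sigma'$ into a Darboux chart for $\omega_t$ at $p$, and it multiplies $\omega_t$ by a constant. A dilation of $\mathbb R^{2n}$ removes this constant. Composing these maps gives the embedding $j$.

The last assertion of the theorem follows from Hessian comparison. ∎
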